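# Closed minimal and constant mean curvature surfaces of higher genus are transcendental

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no closed immersed minimal surface of genus at least two in $S^3$ is algebraic. The same holds for closed surfaces of constant mean curvature in $S^3$, $\mathbb R^3$ and $\mathbb H^3$. In particular, the great sphere and the Clifford torus are the only closed embedded algebraic minimal surfaces in $S^3$. The obstruction is local: a single isolated umbilic forces transcendence. The proof applies Galois conjugation to Taylor coefficients, following an idea of Monterde and Ongay.

## 1. Introduction

Let $\mathbb M_c$, for $c=0,1,-1$, denote $\mathbb R^3$, the sphere $S^3\subset\mathbb R^4$, or the hyperboloid $\mathbb H^3\subset\mathbb R^{3,1}$. Surfaces are connected and immersed. A surface is *algebraic* if it lies in the zero set of a polynomial that does not vanish identically on $\mathbb M_c$. We write CMC for constant mean curvature.

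### Known results

Hsiang [Hs] asked in 1967 which closed minimal hypersurfaces of spheres are algebraic. Lawson [La] found infinitely many algebraic minimal tori in $S^3$. He also constructed embedded minimal surfaces $\xi_{k,l}$ of genus $kl$, and conjectured that $\xi_{2,2}$ is not algebraic.

The strongest result in higher genus is due to L. Heller and S. Heller [HH] (October 2026): **the Lawson surfaces $\xi_{k,l}$ with $kl>1$ are not algebraic.** Their proof uses the symmetries of these surfaces and the great circles they contain. They also record Bryant's examples of non-algebraic minimal tori.

Other results restrict the degree or exclude singularities. Algebraic minimal surfaces in $S^3$ are classified up to degree three [Hs, P1, Wa]. In $\mathbb R^3$, algebraic surfaces of nonzero CMC are spheres or cylinders if they have degree at most three [P2] or are nonsingular [BC, BBCF]. The latter hypothesis excludes self-intersections, and hence all closed CMC surfaces of positive genus in $\mathbb R^3$.

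### New results

We settle the question for all surfaces of higher genus, with no assumption on symmetry, degree or embeddedness.

**Theorem A.** *Let $S\subset\mathbb M_c$ be an algebraic surface, not necessarily complete, of constant mean curvature $H$, where $H^2+c\ne0$. Then $S$ is totally umbilic or has no umbilic points.*

**Theorem B.**

1. *No closed CMC surface of negative Euler characteristic in $S^3$, $\mathbb R^3$ or $\mathbb H^3$ is algebraic.*
2. *The closed embedded algebraic CMC surfaces in $S^3$ are, up to congruence, the round spheres and the tori $S^1(r)\times S^1(\sqrt{1-r^2})$. The minimal ones are the great sphere and the Clifford torus.*

This covers, for example, the higher-genus surfaces of Karcher–Pinkall–Sterling [KPS], Kapouleas–Yang [KY] and Kapouleas [Ka]. The next theorem applies to the links of all algebraic minimal hypercones in $\mathbb R^4$, whatever their singularities.

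**Theorem C.** *Every algebraic minimal surface in $S^3$, not necessarily complete, is part of a great sphere or of a closed immersed minimal torus.*

The hypothesis $H^2+c\neq0$ in Theorem A is needed: the minimal surface in $\mathbb R^3$ with Weierstrass data $(\xi^2,d\xi)$ is algebraic and has an isolated umbilic. Lawson's tori show that the genus bound is sharp. We do not determine which immersed tori are algebraic.

### Method

Monterde and Ongay [MO] proved that the distance trisector curve is transcendental. They locate the field containing its Taylor coefficients and apply a Galois automorphism to them. This produces a conjugate solution of the same equations, whose behaviour contradicts algebraicity.

We follow this plan with a function field in place of their number field. Algebraicity forces the Taylor coefficients of the metric at an umbilic into the function field $k$ of a curve. We conjugate the moving frame by differential Galois automorphisms over $k$, and find that the umbilic permits no nontrivial conjugate. This produces a special point of the curve. Re-expanding the coefficients there gives a second solution with the same algebraic relations, which we show is too transcendental to satisfy them.

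The frame and its factorization are formal versions of those of Dorfmeister–Pedit–Wu [DPW]. Step 2 below is a Galois analogue of the fact that umbilics make the dressing isotropy trivial [DH]. Step 4 uses the finite-rank approximation argument of non-archimedean Fredholm theory. We prove what we need from these sources.

## 2. Reduction to a statement about power series

Let $\mathcal O$ be the ring of holomorphic functions on a disc with coordinate $z$, and let $L$ be its fraction field. Fix an integer $N\ge1$. On $L((w))$ put
$$D=\partial_z,\qquad \theta=w\partial_w,\qquad D'=w^{-N}\theta .$$
Write $\mathbb C\langle\rho\rangle$ for the field generated over $\mathbb C$ by all $D^aD'^b\rho$ with $a,b\geq 0$. The notation $D'\log\rho$ means $D'\rho/\rho$.

**Theorem D.** *Let $\rho=w^jh$, where $|j|<N$ and $h$ is a unit of $\mathcal O[[w]]$. Suppose that*
$$DD'\log\rho=2(\rho^{-1}-\rho) \tag{1}$$
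*and that $\mathbb C\langle\rho\rangle$ has transcendence degree at most $2$ over $\mathbb C$. Then $\rho\in\mathcal O[[w^N]]$. In particular $j=0$.*

We prove this in Section 3. First we derive its geometric consequence.

In a conformal coordinate $\xi$, a CMC surface is real analytic and has fundamental forms
$$\mathrm I=E|d\xi|^2,\qquad \mathrm{II}=H\,\mathrm I+\operatorname{Re}(Q\,d\xi^2),$$
where the Hopf differential $Q\,d\xi^2$ is holomorphic. The principal curvatures are $H\pm\mu$, with $\mu=|Q|/E$. Put $\kappa=H^2+c$. The Gauss equation is
$$2(\log E)_{\xi\bar\xi}=|Q|^2/E-\kappa E. \tag{2}$$
Near a zero of $Q$ of order $r$, we may choose $\xi$ so that $Q=\xi^r$. For use in Section 5, we allow a branch point.

**Proposition 1.** *Consider an algebraic CMC immersion of a punctured disc, with $\kappa\ne0$. Suppose that $Q=\xi^r$ and $E=|\xi|^{2e}E_0$, where $0\le e\le r$ are integers and $E_0$ is positive and real analytic at $0$. Then $r=2e$, and $E_0$ is a power series in $\xi^{e+1}$ and $\bar\xi^{e+1}$.*

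*Proof.* Fix a square root of $\kappa$, possibly imaginary, and set
$$\rho=\frac{\sqrt\kappa}{\mu}=\sqrt\kappa\,(\xi\bar\xi)^{e-r/2}E_0,\qquad D=\xi^{-r/2}\partial_\xi,\qquad D'=\frac4{\sqrt\kappa}\,\bar\xi^{-r/2}\partial_{\bar\xi}.$$
Then (2) becomes (1).

Near a generic point, the surface is the graph of an algebraic function in a rational chart of $\mathbb M_c$. There $\mu$ and the unit principal vector fields $e_1,e_2$ are algebraic in the two graph coordinates. Put $z=\int\xi^{r/2}d\xi$. Then $\mathrm I=\mu^{-1}|dz|^2$ and the Hopf differential is $dz^2$. Hence $D$ and $D'$ are constant multiples of $\mu^{-1/2}(e_1\mp ie_2)$, so they preserve algebraic functions. It follows that any three of the functions $D^aD'^b\rho$ are algebraically dependent.

Now treat $\xi^{1/2}$ and $\bar\xi^{1/2}$ as independent variables. The functions $D^aD'^b\rho$ are meromorphic on a bidisc about the origin. Their polynomial relations persist there by the identity theorem.

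Put $N=r+2$ and $\bar\xi^{1/2}=\lambda w$, choosing the constant $\lambda$ so that $D'=w^{-N}\theta$. Let $z$ range over a small disc on which $\xi$ is small and nonzero. Then $\rho=w^{2e-r}h$ with $h$ a unit of $\mathcal O[[w]]$, and $|2e-r|<N$.

Theorem D gives $r=2e$ and shows that $E_0$ involves $\bar\xi$ only through $\bar\xi^{e+1}$. Since $E_0$ is real, the same holds for $\xi$. ∎

*Proof of Theorem A.* If $S$ is not totally umbilic, an umbilic is a zero of $Q$ of finite order $r\ge1$. This contradicts Proposition 1 with $e=0$. ∎

## 3. Proof of Theorem D

Put $K=\mathbb C\langle\rho\rangle$, and assume for a contradiction that $\rho\notin\mathcal O[[w^N]]$. Since $D'w^i=iw^{i-N}$, we have the following observation:
$$\text{if }D'^r\varphi\in L[[w]]\text{ for all }r\ge0,\text{ then }\varphi\in L[[w^N]]. \tag{3}$$

### Step 1. The field of Taylor coefficients

**Lemma 2.** *There is a $D$-stable subfield $k\subset L$, finitely generated and of transcendence degree one over $\mathbb C$, such that $h\in k[[w]]$.*

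*Proof.* Let $K_r$ be generated by the derivatives of $\rho$ of order at most $r$. For large $r$, the field $K_{r+1}$ is algebraic over $K_r$. Differentiating minimal polynomials shows that $K_{r+1}$ is then stable under $D$ and $D'$. So $K=K_{r+1}$ is finitely generated.

By (3), some $\varphi\in K$ has $w$-order $d<0$. Then $d\cdot\varphi/D'\varphi=w^N(1+O(w))$. Adjoin its $N$-th root $\pi=w+O(w^2)$. The finite extension $\widetilde K=K(\pi)\subset L((w))$ is stable under $D$ and $D'$.

Let $k$ be the field of constant terms of elements of $\widetilde K\cap L[[w]]$. It is $D$-stable. Let $\widehat K$ be the $w$-adic closure of $\widetilde K$, which is a $D'$-stable field. Dividing by powers of $\pi$ shows that every nonzero element of $\widehat K$ has leading coefficient in $k$.

We claim that $w\in\widehat K$. Suppose that $\psi=w+\gamma w^{r+1}+O(w^{r+2})$ lies in $\widetilde K$, with $r\ge1$. Then
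$$\psi^{N-1}D'\psi=1+(N+r)\gamma w^r+O(w^{r+1}),$$
and so
$$\psi-\frac{\psi\,(\psi^{N-1}D'\psi-1)}{N+r}=w+O(w^{r+2}).$$
Starting from $\pi$ and iterating proves the claim.

Thus $\widehat K$ is stable under $\theta=w^ND'$. For $\varphi=\sum_{i\ge i_0}\varphi_iw^i\in\widehat K$, we have
$$\prod_{i_0\le i<l}(\theta-i)\,\varphi=(l-i_0)!\,\varphi_lw^l+O(w^{l+1}).$$
Hence every $\varphi_l$ lies in $k$. In particular $h\in k[[w]]$.

If $k=\mathbb C$, then $D\rho=0$, and (1) gives $\rho=\pm1$, contrary to our assumption. So some $y\in\widetilde K\cap L[[w]]$ has constant term $y_0\notin\mathbb C$. Then $y$ and $\pi$ are algebraically independent, and the residue field of $\mathbb C(y,\pi)$ is $\mathbb C(y_0)$. Since $\widetilde K$ is finitely generated of transcendence degree at most two,
$$[k:\mathbb C(y_0)]\le[\widetilde K:\mathbb C(y,\pi)]<\infty .\qquad ∎$$

### Step 2. Conjugating the frame

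Put $m=N+j\ge1$ and $n=N-j\ge1$. Let $t$ be an indeterminate, and define
$$U=t\begin{pmatrix}0&h\\h^{-1}&0\end{pmatrix},\qquad V=\begin{pmatrix}\chi&-w^n/t\\-w^m/t&-\chi\end{pmatrix},\qquad \chi=-\frac{\theta h}{2h}.$$
Equation (1) reads $D\theta\log h=2(w^n/h-w^mh)$. This is equivalent to
$$\theta U-DV=UV-VU. \tag{4}$$

Choose $z_0$ with $\rho(z_0,w)\notin\mathbb C[[w^N]]$. Let $V_0$ and $\chi_0$ be the values of $V$ and $\chi$ at $z=z_0$. Successive integration gives a unique $G=I+\sum_{l\ge1}G_lt^l$ in $SL_2(\mathcal O[[w,t]])$ with $DG=GU$ and $G|_{z=z_0}=I$.

By (4), the matrix $X=\theta G-GV+V_0G$ satisfies $DX=XU$. It vanishes at $z_0$, so it is zero. Therefore
$$DG=GU,\qquad \theta G=GV-V_0G. \tag{5}$$

**Lemma 3.** *All Taylor coefficients of $G$ lie in $k$.*

*Proof.* Let $\Lambda_r\subset L$ be generated over $k$ by the coefficients of $G$ modulo $(w^r,t^r)$. Consider left multiplication by $G$, written in a basis of $M_2(\mathbb C[w,t]/(w^r,t^r))$. By (5) and Lemma 2, this is a fundamental matrix of a linear differential system over $k$. Its entries generate $\Lambda_r$, whose field of constants is $\mathbb C$. So $\Lambda_r/k$ is a Picard–Vessiot extension.

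We use two standard facts [PS, §1.4]. The fixed field of the differential Galois group of $\Lambda_r/k$ is $k$, and every element of this group extends to $\Lambda_{r+1}$. It therefore suffices to show that every differential automorphism $\sigma$ of $\bigcup_r\Lambda_r$ over $k$ fixes $G$.

Apply $\sigma$ to the coefficients of $G$. The conjugate $G^\sigma$ also solves (5). Hence $M=G^\sigma G^{-1}$ satisfies
$$M\in SL_2(\mathbb C[[w,t]]),\qquad M\equiv I \pmod t,\qquad \theta M=MV_0-V_0M .$$
With $A=M_{11}-M_{22}$, $B=M_{12}$ and $C=M_{21}$, this gives
$$\begin{aligned}\theta A&=-2t^{-1}(w^mB-w^nC),\\ \theta B&=-2\chi_0B-t^{-1}w^nA,\\ \theta C&=2\chi_0C+t^{-1}w^mA.\end{aligned} \tag{6}$$
In particular $\theta(A^2+4BC)=0$.

Suppose that $M\ne I$. Then $M$ is not scalar. Let $A_i,B_i,C_i\in\mathbb C[[w]]$ denote the coefficients of $t^i$, and let $l$ be least with $(A_l,B_l,C_l)\ne0$.

The coefficient of $t^{l-1}$ in (6) gives $A_l=0$ and $w^mB_l=w^nC_l$. The coefficient of $t^{2l}$ in $A^2+4BC$ then shows that $B_lC_l$ is a nonzero constant. Thus $B_l$ and $C_l$ are units, which forces $m=n=N$ and $j=0$. (At an umbilic of an immersion $j\neq0$, so this is already a contradiction.)

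It follows that $B_l=C_l$ is a nonzero constant. The coefficient of $t^l$ in the second equation of (6) gives
$$w^{-N}\chi_0=-A_{l+1}/(2B_l).$$
Dividing (6) by $w^N$, we see that the $\mathbb C$-subalgebra of $\mathbb C[[w]]$ generated by all $A_i,B_i,C_i$ is stable under $D'$. By (3), it lies in $\mathbb C[[w^N]]$. So $\chi_0\in\mathbb C[[w^N]]$, and hence $\rho(z_0,w)=h(z_0,w)\in\mathbb C[[w^N]]$. This contradicts the choice of $z_0$. Therefore $M=I$. ∎

### Step 3. A special point of the curve

Let $\mathcal C$ be the compact Riemann surface with function field $k$. Define a meromorphic $1$-form $\eta$ on $\mathcal C$ by $d\varphi=(D\varphi)\eta$ for $\varphi\in k$. Put
$$\Phi=G|_{w=0}=\sum_l\Phi_lt^l\in SL_2(k[[t]]).$$

**Lemma 4.** *At some point of $\mathcal C$, the form $\eta$ has a pole of order $p+1\ge2$. At that point, the entries of $\Phi_l$ have poles of order at most $lp+O(1)$.*

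*Proof.* Put $h_0=h|_{w=0}$, $\alpha=h_0\eta$ and $\beta=\eta/h_0$. The matrices $\Phi_l$ are alternately diagonal and antidiagonal. The nonzero entries $\varphi_l$ of their first rows satisfy $\varphi_0=1$ and
$$d\varphi_{l+1}=\varphi_l\alpha\quad(l\text{ even}),\qquad d\varphi_{l+1}=\varphi_l\beta\quad(l\text{ odd}).$$
The second rows satisfy the same recursion with $\alpha$ and $\beta$ interchanged.

At any point of $\mathcal C$, put
$$a=-1-\operatorname{ord}\alpha,\qquad b=-1-\operatorname{ord}\beta,\qquad p=-1-\operatorname{ord}\eta .$$
Then $a+b=2p$. Let $d_l\ge0$ be the pole order of $\varphi_l$. We have $d_{l+1}\le\max(0,d_l+a)$ for even $l$, and the same bound with $b$ for odd $l$. Therefore
$$d_l\le l\max(p,0)+\max(a,b,0). \tag{7}$$
The same bound holds for the second rows.

Suppose that $p\le0$ at every point. Since $a=b=-1$ at all but finitely many points, (7) puts all the $\varphi_l$ in one finite-dimensional Riemann–Roch space. However, the operator $\varphi\mapsto h_0^{-1}D(h_0D\varphi)$ sends $\varphi_{2l+2}$ to $\varphi_{2l}$ and kills $\varphi_0=1$. So the $\varphi_{2l}$ are linearly independent, a contradiction.

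Thus $p\ge1$ at some point, and (7) gives the estimate. ∎

Fix such a point and a local parameter $x$ there. This embeds $k$ in $\mathbb K=\mathbb C((x))$. After rescaling $x$,
$$D=x^p\varepsilon(x)\,x\partial_x,\qquad \varepsilon\in\mathbb C[[x]],\qquad \varepsilon(0)=-1/p .$$
From now on we regard $\rho$ as an element of $\mathbb K((w))$. It still solves (1), and its derivatives satisfy the same algebraic relations.

### Step 4. Continuing the new solution

Put $s_0=p/N$. For $s>s_0$, give the monomial $x^aw^b$ the *weight* $a+sb$. Call a series *convergent* if it has only finitely many monomials of weight below any given bound. The weight of a convergent series is the least weight of its monomials, and the weight of $0$ is $+\infty$.

Let $R_s$ be the ring of convergent series in $\mathbb K[[w]]$. It is stable under $D$ and $\theta$.

**Lemma 5.** *For every $s>s_0$, the series $\rho$ lies in the fraction field of $R_s$.*

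*Proof.* Work in the ring $\mathcal A=M_2(\mathbb K((t))[[w]])$. Give $t$ a weight $\tau$ with $p<\tau<Ns$. Let $P_+$ be the projection onto strictly positive powers of $t$, and put $P_-=1-P_+$. The convergent elements of $\mathcal A$ form a subring stable under $P_\pm$. By Lemma 4, it contains $\Phi$ and its adjugate $\Phi^{-1}$.

Since $V_0\equiv0\pmod w$, there is a unique $\Psi\in SL_2(\mathbb C[t^{-1}][[w]])$ with
$$\theta\Psi=\Psi V_0,\qquad \Psi\equiv I\pmod w .$$
In a product of entries of $V_0$ arising from matrix multiplication, the off-diagonal factors $w^n/t$ and $w^m/t$ alternate. Since $m+n=2N$, the coefficient of $t^{-l}$ in $\Psi$ is divisible by $w^{(l-1)N}$ for $l\geq 1$. The corresponding term of $\Psi$ therefore has weight at least
$$l(Ns-\tau)-Ns. \tag{8}$$
So $\Psi$ and $\Psi^{-1}$ are convergent.

By (5), the matrix $\Omega=\Phi^{-1}\Psi G$ satisfies $\theta\Omega=\Omega V$ and $\Omega\equiv I\pmod w$. Solving recursively in $w$ shows that $\Omega$ has no positive powers of $t$. Put $Y=P_+(\Psi G)$ and $g=G-I$. Then
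$$0=P_+\Omega=\Phi^{-1}Y+P_+\big(\Phi^{-1}P_-(\Psi G)\big),\qquad g=P_+(\Psi^{-1}Y).$$
Eliminating $Y$ gives
$$g+Tg=-TI,\qquad\text{where } TX=P_+\Big(\Psi^{-1}\Phi\,P_+\big(\Phi^{-1}P_-(\Psi X)\big)\Big). \tag{9}$$

The operator $T$ is $\mathbb K[[w]]$-linear and preserves convergence. On $P_+\mathcal A$ it raises the $w$-order, because there $P_-(\Psi X)=P_-((\Psi-I)X)$.

Let $\Pi$ project $P_+\mathcal A$ onto the powers $t,\dots,t^\ell$, and put $T_1=T(1-\Pi)$. In $P_-(\Psi(1-\Pi)X)$, only the terms $t^{-l}$ of $\Psi$ with $l>\ell$ contribute. By (8), we can choose $\ell$ so large that $T_1$ raises the weight of every convergent element by at least $1$.

The $w$-adic sum $J=\sum_{i\ge0}(-T_1)^i$ then inverts $1+T_1$ on $P_+\mathcal A$ and preserves convergence. Applying $\Pi J$ to (9) gives
$$(1+\Pi JT)\,\Pi g=-\Pi JTI .$$
This is a square linear system for the $4\ell$ entries of $G_1,\dots,G_\ell$. Its matrix and right side have entries in $R_s$, and its matrix is the identity modulo $w$. By Cramer's rule, the entries of $G_1$ lie in $\operatorname{Frac}R_s$. So does $h=D(G_1)_{12}$, and hence $\rho$. ∎

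### Step 5. The leading part

For irrational $s>s_0$, let $F_s$ be the set of convergent sums $\sum c_{ab}x^aw^b$ over $(a,b)\in\mathbb Z^2$. Distinct monomials have distinct weights, so geometric series show that $F_s$ is a field. It contains $R_s$, and $D,D'$ act on it termwise.

By Lemma 5, $K$ embeds in $F_s$ compatibly with $D$ and $D'$. In $F_s$, write
$$\rho=\lambda\, x^aw^b\exp(u),$$
where $\lambda\in\mathbb C^\times$ and $u$ has positive weight. These data depend on $s$. Equation (1) becomes
$$x\partial_x\,\theta u=2\varepsilon^{-1}x^{-p}w^N(\rho^{-1}-\rho). \tag{10}$$
The left side has positive weight. If $(a,b)\ne(0,0)$, then $\rho^{-1}-\rho$ has weight $-|a+sb|$. So in all cases
$$|a+sb|<N(s-s_0). \tag{11}$$

**Claim.** *If $s$ is close enough to $s_0$, then $a+s_0b=0$.*

If exactly one of $a,b$ is zero, then $|a+sb|\ge\min(1,s_0)$. This contradicts (11) for $s$ near $s_0$.

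If $ab\ne0$, the elements $\rho$, $D\rho/\rho$ and $D'\rho/\rho$ have weights $a+sb$, $p$ and $-Ns$. They satisfy a nonzero polynomial relation over $\mathbb C$ that does not depend on $s$. Two monomials of this relation must have equal weight. Hence
$$e_1(a+sb)+e_2p-e_3Ns=0$$
for a nonzero integer triple $(e_1,e_2,e_3)$ in a fixed finite set. Since $s$ is irrational, $e_1a=-e_2p$ and $e_1b=e_3N$. Thus $e_1\ne0$, and $(a,b)$ lies in a fixed finite set. For $s$ near $s_0$, inequality (11) excludes every pair in that set with $a+s_0b\neq0$. This proves the claim.

Fix such an $s$. Define the *degree* of $x^iw^l$ to be $i+s_0l\in\frac1N\mathbb Z$. By the claim and (11), the monomials
$$\nu_\pm=x^{-p}w^N(x^aw^b)^{\pm1}$$
have degree zero and positive weight.

**Claim.** *Every monomial of $u$ has nonnegative degree.*

Otherwise, among the monomials of $u$ of negative degree, take the one $x^iw^l$ of least weight. From $i+sl>0>i+s_0l$ we get $l>0>i$. So $x^iw^l$ occurs on the left of (10).

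Every monomial on the right is a product of $\nu_+$ or $\nu_-$, a nonnegative power of $x$, and some monomials of $u$. If such a product equals $x^iw^l$, those monomials of $u$ have smaller weight, and hence nonnegative degree. Then $x^iw^l$ has nonnegative degree, a contradiction. This proves the claim.

So $\rho$ and all its derivatives lie in the subring of $F_s$ of series whose degrees are bounded below. For nonzero $y$ in this ring, let $\operatorname{in}(y)$ be its homogeneous part of lowest degree. This operation is multiplicative. Taking the lowest-degree part of a polynomial relation shows:

$(*)$ *If $\operatorname{in}(y_1),\dots,\operatorname{in}(y_r)$ are algebraically independent over $\mathbb C$, then so are $y_1,\dots,y_r$.*

Put
$$Z=x^{-p},\qquad W=w^N/N,\qquad D_0=-p^{-1}x^{p+1}\partial_x .$$
Then $D_0=\partial_Z$ is the lowest-degree part of $D$, and $D'=\partial_W$. These two derivations change degree by $p$ and $-p$. An element $y$ is homogeneous of degree $d$ exactly when
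$$WD'y-ZD_0y=(d/p)\,y. \tag{12}$$

The element $\rho_0=\operatorname{in}(\rho)$ has degree zero. If $\rho_0\neq\pm1$, put $y=\rho$. If $\rho_0=\pm1$, put $y=\rho-\rho_0$, which is nonzero and has only terms of positive degree. Let $y_0=\operatorname{in}(y)$.

Write (1) as $\rho\,DD'\rho-D\rho\,D'\rho=2(\rho-\rho^3)$ and take the part of the same degree as $y_0$. In the two cases we obtain, respectively,
$$D_0D'\log y_0=2(y_0^{-1}-y_0)\neq0,\qquad\text{or}\qquad D_0D'y_0=\mp4y_0\ne0. \tag{13}$$

### Step 6. The contradiction

First we show that **$y_0$ is transcendental over $\mathbb C(Z,W)$.** Otherwise, expand it as a Puiseux series at $Z=\infty$, with coefficients algebraic over $\mathbb C(W)$. The derivations act termwise. The derivation $D_0$ lowers the leading exponent of $Z$ by at least one, and $D'$ does not raise it.

This rules out the second equation in (13). In the first equation, the left side has leading exponent at most $-1$. So $y_0=\pm1+\delta$, where $\delta\neq0$ has leading exponent $q<0$. The right side then has leading exponent $q$, while the left side has leading exponent at most $q-1$. This is impossible too.

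Now let $K^0$ be the field generated over $\mathbb C$ by all $D_0^iD'^ly_0$. We show that **$Z,W\in K^0$.**

By (13), $y_1=D_0y_0$ is nonzero. Equation (12), applied to $y_0$ and to $y_1$, is a linear system for $Z,W$ over $K^0$. Up to sign, its determinant is $y_1^2\,D_0(D'y_0/y_1)$.

Suppose that the determinant vanishes. Then $D'y_0/y_1$ is independent of $x$ and homogeneous of degree $-2p$. So it equals $c_1W^{-2}$ for some $c_1\in\mathbb C$. Let $\gamma=\deg(y_0)/p\in\mathbb Q$. Equation (12) gives
$$D_0\log y_0=-\frac{\gamma}{Z-c_1/W},\qquad D'\log y_0=-\frac{\gamma\, c_1W^{-2}}{Z-c_1/W}.$$
If $q\geq1$ is a denominator of $\gamma$, then $y_0^{\,q}(Z-c_1/W)^{q\gamma}$ is killed by both derivations, so it is constant. This contradicts the transcendence of $y_0$. The determinant is therefore nonzero, and $Z,W\in K^0$.

Thus $K^0$ contains the algebraically independent elements $Z,W,y_0$. So three of its generators $D_0^iD'^ly_0$ are algebraically independent. Being nonzero, they equal $\operatorname{in}(D^iD'^ly)$. By $(*)$, the field $K$ has transcendence degree at least three. This contradiction proves Theorem D. ∎

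## 4. Proof of Theorem B

(1) By the maximum principle, a closed CMC surface has $H^2+c>0$. Pass to the orientation cover if necessary, so that the genus is $g\ge2$. The surface is not totally umbilic, so its Hopf differential has $4g-4>0$ zeros. Theorem A shows that it is not algebraic.

(2) The listed surfaces are algebraic. Conversely, a closed embedded algebraic CMC surface in $S^3$ has genus at most one by (1). In genus zero, the Hopf differential vanishes and the surface is a round sphere.

In genus one we use the theorems of Brendle [Br] and Andrews–Li [AL, Theorem 1 and §§4–5]. An embedded minimal torus is the Clifford torus. An embedded CMC torus that is not a product of circles is congruent to a rotational surface
$$\big(\sqrt u\,e^{iv},\ \sqrt{1-u}\,e^{i\vartheta}\big)\in\mathbb C^2,$$
where
$$d\vartheta=\frac{(Hu+a)\,du}{2(1-u)\sqrt{u\,q(u)}},\qquad q(u)=u(1-u)-(Hu+a)^2 .$$
Here $H\ge0$, $a>0$, and $u$ oscillates between the roots $0<u_1<u_2<1$ of $q$.

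If this torus were algebraic, its profile curve would be algebraic, and $e^{i\vartheta}$ would be an algebraic function of $u$. Continue this function along a loop around $[0,u_1]$. The square root returns to itself, and $\vartheta$ changes by $\pm2\int_0^{u_1}d\vartheta$.

On $(0,u_1)$ we have $uq(u)<0$ and $Hu+a>0$. So this change is nonzero and purely imaginary. Hence $e^{i\vartheta}$ has infinitely many branches, a contradiction. ∎

## 5. Proof of Theorem C

Assume that the surface $S$ is not totally geodesic. Its Zariski closure in $\mathbb{CP}^4$ is an irreducible surface $X$ defined over $\mathbb R$. Let $f:Y\to X$ be a resolution of singularities over $\mathbb R$. Choose a component $Y_0$ of the compact surface $Y(\mathbb R)$ whose image contains an open piece of $S$. By analyticity, $f:Y_0\to S^3$ is minimal wherever it is an immersion.

**The map $f|_{Y_0}$ has finitely many critical values.** Otherwise its critical set contains an arc on which $f$ is nonconstant. Near a generic point of this arc, there are analytic coordinates on $Y_0$ and $S^3$ in which the arc is $\{s=0\}$ and
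$$f(a,s)=(a,\ s^d,\ \varphi(a,s)),\qquad \varphi=O(s^d).$$
To obtain them, straighten the image arc and let $d$ be the smaller vanishing order of the two transverse coordinates.

For $y>0$, the function $u(a,y)=\varphi(a,y^{1/d})$ solves the minimal surface equation in these coordinates. This equation is quasilinear and elliptic, with coefficients analytic in $(a,y,u,\nabla u)$.

Suppose that $u$ has a term with non-integer exponent, and let $u_\gamma(a)y^\gamma$ be the first. Then $\gamma>1$. The coefficient of $y^{\gamma-2}$ in the equation is a nonzero multiple of $\gamma(\gamma-1)u_\gamma$, which is impossible. So $\varphi$ is a series in $s^d$. Since $f$ is birational, its complexification is generically injective, and hence $d=1$. Then the arc is not critical, a contradiction.

**Compactification.** Remove from $Y_0$ the preimage of the critical values. Take a component meeting the chosen piece of $S$, and pass to its orientation cover if necessary. The component is semialgebraic, so we obtain a minimal surface of finite topology and finite area. Along each annular end, $f$ tends to some point $q\in S^3$.

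Put $v=1-\langle f,q\rangle$. Minimality gives $\Delta v=2(1-v)$, and we have $|\nabla v|^2\le2v-v^2$. Hence $\Delta\log v\ge-1$. So $\log v+v$ is subharmonic where $v\le\frac12$, and it tends to $-\infty$ along the end. Circular means of subharmonic functions are convex in the logarithm of the radius. The end must therefore be conformally a punctured disc.

A finite-energy harmonic map from a punctured disc to a compact manifold extends smoothly across the puncture [SU, Theorem 3.6]. We thus obtain a weakly conformal harmonic map $f:\Sigma\to S^3$ from a closed Riemann surface. It is real analytic by elliptic regularity.

**All branch points are false.** In a coordinate $\xi$ centred at any point of $\Sigma$, we have
$$f_{\xi\bar\xi}=-\langle f_\xi,f_{\bar\xi}\rangle f .$$
After complexification, this is a linear differential equation in $\bar\xi$ for $f_\xi$. Therefore $f_\xi=\xi^eg$ with $g$ analytic and $g(0)\ne0$, where $e$ is the vanishing order of $f_\xi|_{\bar\xi=0}$.

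The metric coefficient is $E=2|\xi|^{2e}|g|^2$. If $\nu$ is the unit normal, then $Q$ is a constant multiple of $\xi^e\langle g_\xi,\nu\rangle$. So $Q$ is holomorphic at $0$, of some order $r\ge e$.

Normalize $Q=\xi^r$ and apply Proposition 1. Both fundamental forms are then pulled back under $\xi\mapsto\xi^{e+1}$, from a nondegenerate analytic metric and a second fundamental form without umbilics. By Bonnet's theorem, $f$ is locally the composite of this power map with a minimal embedding without umbilics.

**Conclusion.** The germs of oriented analytic surfaces in $S^3$ form a Hausdorff space that is locally a surface immersed in $S^3$. Send each point of $\Sigma$ to the germ of the image under $f$ of a small neighbourhood of that point. By the preceding paragraph, this map is well defined, continuous and open. Its image is therefore a compact connected component of the space of germs.

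This component is a closed oriented immersed minimal surface. It contains $S$, since $S$ is connected. It has no umbilics, so it is a torus. ∎
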